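\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Fix}{\mathsf{Fix}}
\newcommand{\FixN}{\mathsf{Fix_N}}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title{The conjugacy problem for polynomially growing elements of $\Out(F_n)$ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
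Fix $n$. We show that conjugacy of two polynomially growing elements of $\Out(F_n)$, given by the images of a basis, can be decided in deterministic polynomial time. Conjugate elements have a conjugator of polynomial size, and the algorithm finds one. The same holds in $\Aut(F_n)$. Feighn and Handel proved decidability for unipotent polynomially growing elements. We remove the unipotence hypothesis and bound both the running time and the conjugator.
\end{abstract}

\section{Introduction}

This paper is about the complexity of the conjugacy problem in $\Out(F_n)$. Given $\phi$ and $\psi$, how quickly can one decide whether $\psi=\theta\phi\theta^{-1}$ for some $\theta$, and how large must $\theta$ be?

For fully irreducible elements, decidability is due to Sela \cite{Se}, with train track proofs by Los \cite{Los} and Lustig \cite{Lu}. Dahmani \cite{Da} treated atoroidal elements, and Dahmani, Francaviglia, Martino and Touikan \cite{DFMT} treated rank three.

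In polynomial growth, Cohen and Lustig \cite{CL} settled the case of Dehn twists, and Krsti\'c, Lustig and Vogtmann \cite{KLV} that of linear growth. The closest earlier result is the theorem of Feighn and Handel \cite[Theorem~1.1]{FH}: conjugacy is decidable among {\sf UPG} elements, those that grow polynomially and act unipotently on homology. Dahmani and Touikan \cite{DT1} reduced the general problem to questions about mapping tori of polynomially growing elements, and this reduction is applied in \cite{DT2,Ba}. Andrew, Guerch, Horbez and Wade \cite{AGHW} recently proved that all centralizers in $\Out(F_n)$ are of type {\sf VF}.

The algorithms in these papers do not come with polynomial bounds. Such bounds are known for some neighboring problems, for instance detecting full irreducibility \cite{Ka} and Whitehead minimization \cite{RVW}.

Fix a basis of $F_n$, and let $\|\Phi\|$ be the total length of its image under $\Phi\in\Aut(F_n)$. Our main theorem covers all polynomially growing elements, unipotent or not.

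\begin{thm}\label{t:main}
For each $n$ there are a constant $C$ and a deterministic algorithm with the following property. Let $\Phi,\Psi\in\Aut(F_n)$ have polynomially growing outer classes $\phi,\psi$, and let $\|\Phi\|,\|\Psi\|\le N$. In at most $CN^C$ steps the algorithm decides whether $\phi$ and $\psi$ are conjugate in $\Out(F_n)$. If they are, it returns $\Theta$ with $\|\Theta\|\le CN^C$ whose outer class conjugates $\phi$ to $\psi$.
\end{thm}

\begin{thm}\label{t:aut}
Let $\Phi,\Psi$ be as above, and let $u_1,\dots,u_m,v_1,\dots,v_m\in F_n$ be a possibly empty list of size at most $N$. With bounds of the same form, one can decide whether some $\Theta\in\Aut(F_n)$ satisfies $\Theta\Phi\Theta^{-1}=\Psi$ and $\Theta(u_i)=v_i$ for all $i$, and find one if so.
\end{thm}

\begin{remark}
We do not estimate $C$, and the algorithm uses finite tables that depend on $n$. Time is measured against the images of the basis. For inputs given as words of length $\ell$ in generators of $\Out(F_n)$, the theorem gives time $2^{O(\ell)}$. We prove nothing about exponentially growing elements.
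\end{remark}

Section~\ref{s:algorithm} outlines the algorithm. Four observations underlie it.

\medskip
$\bullet$ A conjugator is an isomorphism of mapping tori that preserves the maps to $\Z$. It preserves certain natural trees, along which the problem can be cut. Such trees appear in \cite{Ma,BFH,CL,AM,AGHW}. We read them off from a unipotent power of $\phi$, but we let the mapping torus of $\phi$ itself act on them. This removes the unipotence hypothesis.

\medskip
$\bullet$ These trees have polynomial size. The starting point is Proposition~\ref{p:gap}, which is in the spirit of the bound of Clay, Mangahas and Pettet \cite{CMP} on periodic free factors. The trees can then be found in a polynomial-size part of the graph of Goldstein and Turner \cite{GT}. Train track maps are used in proofs but are never computed.

\medskip
$\bullet$ Cutting leaves some integers undetermined. They are analogues of the offsets and the twisting homomorphisms $m_b$ of \cite{FH}. They are governed by a linear system in boundedly many unknowns, so only polynomially many values have to be tried.

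\medskip
$\bullet$ What remains is a Whitehead problem in a virtually free group. We need a polynomial-time solution, a small isomorphism, and control of the stabilizer; for earlier polynomial bounds in special cases see \cite{MS,Lee}. We prove what we need from minimum cuts of line patterns \cite{CM}, using the thin cuts of Dicks and Dunwoody \cite{DD} and the circular structure of crossing minimum cuts \cite{DKL}.

\section{The algorithm}\label{s:algorithm}

The proof is the chain of reductions
\[
\text{Theorems \ref{t:main}, \ref{t:aut}}\Longleftarrow\text{Proposition \ref{p:linked}}\Longleftarrow\text{Proposition \ref{p:linear}}\Longleftarrow\text{Proposition \ref{p:W}}.
\]

\subsection{Theorems \ref{t:main}, \ref{t:aut} $\Longleftarrow$ Proposition \ref{p:linked}}
Conjugacy is a special case of a \emph{linked problem} (Definition~\ref{d:linked}). This asks for isomorphisms of mapping tori that match given paths, up to unknown powers of the monodromy. Proposition~\ref{p:linked} solves linked problems.

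\subsection{Proposition \ref{p:linked} $\Longleftarrow$ Proposition \ref{p:linear}}
If the growth is at least quadratic, there is a natural invariant free splitting. Cutting along it gives a linked problem of smaller rank. We repeat until the growth is at most linear. The trees are found in Sections~\ref{s:short} and~\ref{s:trees}, and the reduction is in Section~\ref{s:linked}.

\subsection{Proposition \ref{p:linear} $\Longleftarrow$ Proposition \ref{p:W}}
In linear growth we cut along the tree of a Dehn twist. This leaves Whitehead problems and linear equations (Section~\ref{s:linear}). Proposition~\ref{p:W} solves Whitehead problems. It is proved first, in Sections~\ref{s:cuts} and~\ref{s:W}.

\section{Background}

\subsection{Short objects and guesses}
The rank $n$ is fixed, and $N\ge2$ is the size of the input. A quantity is \emph{bounded} if it has an upper bound depending only on $n$. An integer, word or automorphism is \emph{short} if its size is at most $CN^C$ with $C$ bounded. A subgroup or graph of groups is short if it is described by boundedly many short words. A vertex, edge or point is short if it is the translate of a chosen orbit representative by a short element. Data in the hypothesis of a statement count as input.

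To \emph{compute} means to compute in polynomial time. To \emph{guess} an object means to choose it from a computed list that is proved to contain it. Our recursions have bounded depth and make boundedly many guesses in all. The deterministic algorithm tries every sequence of guesses, stops each branch after the time allowed for the correct one, and checks any proposed conjugator directly. So it suffices to show that, when a solution exists, correct guesses lead to a short solution.

\begin{lemma}\label{l:rewrite}
In a free group of bounded rank, the inverse of a short automorphism is short. If a short element lies in the subgroup generated by boundedly many short elements, one can compute a short word in those generators that represents it.
\end{lemma}

\begin{proof}
If $\Theta$ is short, the inverse outer class has a short representative $\Theta_1$ by \cite{LSV}; see also \cite{AKB}. Then $\Theta_1\Theta$ is a short inner automorphism, so $\Theta^{-1}$ is short.

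For the second statement, fold the wedge of the generators. Boundedly many folds lower the rank, and each of these has an obvious section. Between them, a composite of folds is a homotopy equivalence taking edges to edges. It is short in bases given by spanning trees, so its inverse is short. Thus a right inverse to the folding map can be maintained throughout, using short reduced words.
\end{proof}

In particular, in a short splitting of a free group over trivial or cyclic subgroups, normal forms of short elements are short and can be computed. We also use bounded cancellation \cite{Co}: a short automorphism moves geodesics of the Cayley tree to within a short distance of geodesics. Hence it respects medians and projections up to a short error.

\subsection{Graded groups, points and links}
Put $K=|GL_n(\Z/3)|$. A \emph{graded group} is a group $H$ with a homomorphism $\chi$, the \emph{height}, to $\Z$ or $\Z/K$, whose kernel $F$, the \emph{fiber}, is free of bounded rank. The \emph{rank} of $H$ is that of $F$. Elements are stored as $xs^k$, with $x\in F$ and $\chi(s)$ a generator of $\chi(H)$. \emph{Isomorphisms always preserve height.} Primes denote the objects attached to a second graded group. Stabilizers are written $H_v$ and $F_v$.

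A \emph{suspension} is a group $G$ graded by $\Z$ that has elements of height $K$, called \emph{lifts}, which induce on $F$ a polynomially growing outer automorphism acting trivially on $H_1(F;\Z/3)$. The mapping torus of a polynomially growing element of $\Out(F_n)$ is a suspension. So is the normalizer in a suspension of a free factor whose conjugacy class is preserved by the lifts. We write $\Fix(t)$ for the centralizer in $F$ of a lift $t$.

A set of \emph{points} is an $H$-set $O$ on which $F$ acts freely with boundedly many orbits. A \emph{link} is a pair of points, and $[x,y]$ is its $F$-orbit. These orbits are the arrows of a groupoid with object set $O/F$, on which $\chi(H)$ acts. If $O\neq\emptyset$, isomorphisms $(H,O)\to(H',O')$ modulo $F'$ are the same as equivariant isomorphisms of groupoids. In a suspension we require each point $o$ to be fixed by a lift $t_o$. We write $f$ for the action of any lift on $F$-orbits.

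Now let $H$ act without inversions on a tree $S$, so that $F$ acts freely on edges with quotient of bounded size. Suppose that each point is \emph{located}, equivariantly, at a vertex. An oriented edge is located at its initial vertex. Let $O_v$ be the set of points and oriented edges located at $v$. If $x,y$ are points or oriented edges and $e_1\cdots e_l$ is the geodesic between their locations, the \emph{turns} of $(x,y)$ are $(x,e_1),(\bar e_1,e_2),\dots,(\bar e_l,y)$. If $l=0$ the only turn is $(x,y)$.

\begin{lemma}\label{l:cut}
Given such data for $H$ and $H'$, fix bijections $S/F\to S'/F'$ and $O/F\to O'/F'$ compatible with incidence, location and the action of $\chi(H)=\chi(H')$. Consider only isomorphisms that induce them. Choose one vertex $v$ in each $H$-orbit, and $v'$ in the matching $F'$-orbit.
\begin{enumerate}
\item Isomorphisms $(H,O,S)\to(H',O',S')$, modulo $F'$, correspond by restriction to families of isomorphisms $(H_v,O_v)\to(H'_{v'},O'_{v'})$, each modulo $F'_{v'}$.
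\item $\theta[x,y]=[x',y']$ if and only if $\theta$ matches the orbits of the turns of $(x,y)$ with those of $(x',y')$, in order.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $F$ acts freely on edges, the groupoid of points and oriented edges is obtained from the disjoint union of the groupoids of the vertices of $S/F$ by joining each object $e$ to $\bar e$ with one arrow. This gives (1), and (2) is the normal form for arrows.
\end{proof}

A condition on a turn at $hv$ is moved to $v$ by applying $h^{-1}$, and an element of the same height on the primed side. By Lemma~\ref{l:rewrite}, these passages can be computed and preserve shortness.

\subsection{CTs}\label{s:ct}
Let $G$ be a suspension of rank at least two. Its lifts represent a {\sf UPG} element \cite{BFH}, which has a CT representative $h:\Gamma\to\Gamma$. We use the following facts from \cite[Sections 3, 4.1, 4.2, 6.1]{FH}.

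\begin{enumerate}
\item[(C1)] The edges are ordered so that $h(E)=E\cdot u_E$, where $u_E$ is a closed path in lower edges. An edge is \emph{fixed} if $u_E$ is trivial, \emph{linear} if $u_E$ is a nonzero power of a root-free closed Nielsen path (a \emph{twist path}), and of \emph{higher order} otherwise. The subgraph $\Gamma_0$ of fixed and linear edges is invariant and contains all Nielsen and exceptional paths.
\item[(C2)] The paths $h(E)$, and high iterates of any circuit, are completely split. Every crossing of a higher order edge is a term of the splitting.
\item[(C3)] Let $\FixN(t)$ be the set of non-repelling fixed points of a lift $t$ in $\partial F$. Call $t$ \emph{principal} if $\FixN(t)$ has at least two points and is not the pair of ends of an axis. This happens exactly when the corresponding lift of $h$ fixes a vertex. Then $\FixN(t)$ consists of $\partial\Fix(t)$ and finitely many $\Fix(t)$-orbits of attractors. The attractors are the ends of the rays $E\cdot u_E\cdot h_\#(u_E)\cdots$, with $E$ of higher order, that start at fixed vertices.
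\item[(C4)] The free factor system $\F_0$ of $\Gamma_0$ is the smallest one carrying the groups $\Fix(t)$ with $t$ principal. It carries every fixed conjugacy class.
\end{enumerate}
Because the action on homology mod $3$ is trivial, we also have the following \cite[Lemma 2.6]{HW}, a consequence of \cite{HM}.
\begin{enumerate}
\item[(C5)] A free splitting that is periodic under the lifts is invariant, and the lifts act trivially on its quotient graph.
\end{enumerate}

\section{Cuts}\label{s:cuts}

In this section $V$ is graded by $\Z/K$, its fiber $F$ has rank $r\ge2$, and $T_0$ is the Cayley tree of $F$.

A \emph{cut} is a partition of $\partial F$ into two nonempty clopen sets, and is denoted by either side. Together with the trivial partition, cuts form a vector space over $\Z/2$ under symmetric difference. Two cuts \emph{cross} if their four intersections, the \emph{corners}, are nonempty. Otherwise they are \emph{nested}. An invariant nested family is the edge set of a minimal tree with finite edge stabilizers and no vertices of valence two \cite{DD}. We call it a \emph{splitting}. It has boundedly many orbits.

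The span of the edges of a splitting $S$ consists of the cuts that split no $\partial F_v$. Indeed, blow up each $v$ to a tree $T_v$ on which $F_v$ acts freely, and write the cut as a finite sum of edges. If it does not split $\partial F_v$, its part in $T_v$ is the coboundary of a finite set of vertices, and so equals a sum of edges of $S$. Thus the span and the free factor system of $S$ determine each other, and chains of such spans have bounded length.

A \emph{line} is the pair of ends of the axis of a nontrivial element of $F$. It \emph{crosses} a cut if it has one end on each side. A \emph{pattern} is the set of $V$-translates of the lines of a short list of elements. The \emph{weight} $c(A)$ is the number of lines of the pattern that cross $A$. If $X,Y$ are opposite corners of crossing cuts $A,B$, then
\begin{equation}\label{e:sub}
c(X)+c(Y)=c(A)+c(B)-2\,\#\{\text{lines joining the other two corners}\}.
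\end{equation}
Positive combinations of weights are also called weights.

The \emph{pattern of a list of generators} is that of all words of length at most $20$ in them. Let $c_0$ be the weight of the pattern of the basis of $F$.

\begin{lemma}\label{l:rich}
If a non-cyclic subgroup of $F$ is not elliptic in a splitting, then some edge is crossed by three lines of the pattern of its generators.
\end{lemma}

\begin{proof}
By Serre's lemma, some word $g$ of length at most two is hyperbolic. Conjugate it by a generator that does not commute with it, obtaining $g_1$. The two axes overlap in at most one period, since otherwise $gg_1^{\pm1}$ would fix an edge. So the axes of $g$, $g^4g_1^4$ and $g^4g_1^{-4}$ share an edge. No two of these elements commute.
\end{proof}

\subsection{Structure trees}
Let $T$ be a splitting on which $F$ acts freely. A cut is \emph{local} if it crosses no edge of $T$. Equivalently, it is a union of directions at one vertex.

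\begin{lemma}\label{l:local}
Suppose that no edge of $T$ is a sum of local cuts of strictly smaller weight. Then every cut $A$ is a sum of local cuts of weight at most $c(A)$.
\end{lemma}

\begin{proof}
Induct on the number of edges crossing $A$. Let $H$ be one of them. The four corners cross fewer edges. The two corners on either side of $H$ sum to $H$, so by induction and the hypothesis one of them has weight at least $c(H)$. By \eqref{e:sub} its opposite corner has weight at most $c(A)$. This gives corners $X\subset H$ and $Y\subset H^c$ of weight at most $c(A)$. If they are adjacent, then $A=X+Y$. If they are opposite, then $A=X+Y+H$, and $c(H)\le c(Y)\le c(A)$ by the choice of $X$. Apply the induction hypothesis to $X$ and $Y$.
\end{proof}

Writing a cut as a sum of edges of $T$ and projecting to $T/F$ gives a class in $H^1(F;\Z/2)$. This class is additive, $F$-invariant and independent of $T$. For $g\in H_1(F;\Z/2)$, call a cut \emph{$g$-odd} if its class is nonzero on $g$.

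\begin{lemma}\label{l:pump}
Let $c$ be the weight of a pattern and let $g\ne0$. Among the $g$-odd cuts of least $c$-weight, there is one whose $c_0$-weight is short.
\end{lemma}

\begin{proof}
The edges of $T_0$ crossing a cut $A$ form a finite subtree, its \emph{hull}. Let $b(A)$ be their number, and let $\nu(A)$ be the measure of the set of pairs crossing $A$ for a fixed geodesic current of full support. For opposite corners of crossing cuts we have $b(X)+b(Y)\le b(A)+b(B)$, and the same inequality for $\nu$ is strict. Only finitely many orbits of cuts have a given value of $b$. So there is an odd cut $A$ minimizing $(c,b,\nu)$ lexicographically.

The cut $A$ is nested with its $F$-translates. For if it crossed one, the parities of the corners would alternate, and one of the two odd corners would be smaller than $A$.

We bound the diameter of the hull. Let $H_1\supset H_2\supset\cdots$ be the half-spaces of the edges of a geodesic in it, and translate each to a standard position. The \emph{state} of $H_i$ records three things: the label of its edge, the parity of $A\cap H_i$, and which of the lines crossing $H_i$ have their end in $H_i$ lying in $A$. The last item is the trace of a translate of $A$ on a fixed set of short cardinality. The translates are nested, so they have only linearly many traces. Thus the number $D$ of states is short.

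Suppose that $H_i$ and $H_j=x^{-1}H_i$ have the same state, with $i<j$. Put
\[A'=(A\setminus H_i)\cup x(A\cap H_j).\]
Then $A'$ is odd. A line with an end outside $H_i$ crosses $A'$ exactly when it crosses $A$. The lines inside $H_i$ that cross $A'$ correspond to the lines inside $H_j$ that cross $A$. So $c(A')\le c(A)$. The same count for edges gives $b(A')<b(A)$, a contradiction. Hence the hull has diameter at most $D$.

Let $S$ be the splitting formed by the $F$-orbit of $A$. We may assume that $A$ is not an edge of $T_0$. The convex hulls of $A$ and $A^c$ then meet in a nonempty tree $Z$ of diameter at most $D$, and we may assume $1\in Z$. Let $x$ be a basis element. If $yA$ separates $A$ from $xA$ in $S$, then $yZ$ contains $1$ or $x$, so $|y|\le D+1$. The translates of the geodesics from $A$ to $xA$ connect all edges of $S$. Their turns therefore generate the vertex groups, and provide a stable letter if there is one, by elements of length $O(D)$. A subgroup of bounded rank generated by such elements has a Stallings graph of size $O(D)$, since each natural edge is crossed by a generator. So $S$ is short, and $c_0(A)$ is short by Lemma~\ref{l:rewrite}.
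\end{proof}

\begin{lemma}\label{l:span}
There is a short $M$ such that every cut $A$ is a sum of cuts $B$ with $c(B)\le c(A)$ and $c_0(B)<M$.
\end{lemma}

\begin{proof}
Let $M_0$ exceed the bound of Lemma~\ref{l:pump} for all $g$, and put $c_1=M_0c+c_0$. Choose a basis of $F$ minimizing the total $c_1$-weight of the edge orbits of its Cayley tree. Let $a$ be a basis element and $e_a$ the corresponding edge. A local cut is $a$-odd exactly when it separates the directions $a$ and $a^{-1}$, and then a Whitehead move substitutes it for $e_a$. So $e_a$ has least $c_1$-weight among the $a$-odd local cuts. Lemma~\ref{l:local} therefore applies to $c_1$, and shows that $e_a$ has least $c_1$-weight among all $a$-odd cuts. By the choice of $M_0$, it has least $c$-weight among them, and $c_0(e_a)<M_0$. Hence Lemma~\ref{l:local} applies to $c$ as well. Local cuts have $c_0$-weight less than $M=2rM_0$.
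\end{proof}

A \emph{structure tree} for $c$ is a splitting such that every cut $A$ is a sum of edges of weight at most $c(A)$.

\begin{prop}\label{p:structure}
Given a pattern and a short $V$-invariant splitting on which $F$ acts freely, one can compute a short $V$-invariant structure tree.
\end{prop}

\begin{proof}
With $M$ as in Lemma~\ref{l:span}, a structure tree for $Mc+c_0$ is one for $c$. We use the weight $Mc+c_0$, and repeat the following two steps.

\emph{Insert.} At each vertex, order the local cuts by weight, breaking ties by the product of the numbers of directions on the two sides. Call a local cut \emph{thin} if it is not a sum of smaller ones at that vertex. Insert all thin cuts. They are nested, by the argument of \cite[II.2]{DD}. Indeed, suppose that thin cuts $A\le B$ cross. Each side of $B$ contains a corner that is at least $B$. The tie-break makes the inequality from \eqref{e:sub} strict, so the two opposite corners are smaller than $A$. They therefore form one side of $A$, contradicting thinness.

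\emph{Collapse.} Delete every edge that is a sum of strictly lighter edges. These are the edges that do not lie in the core of the subgraph of $T/F$ formed by the edges that are at least as heavy.

Let $\mathcal M_k$ be the span of the edges of weight at most $k$. No $\mathcal M_k$ decreases in a round. So $F$ still acts freely and the largest weight does not increase. In particular the $c_0$-weights stay short, and the marking stays short by Lemma~\ref{l:rewrite}. Each $\mathcal M_k$ increases boundedly often. After a short number of rounds there is therefore a round, not the first, in which none increases. At its start, each local cut is a sum of edges of no greater weight, and no edge is a sum of lighter edges. By Lemma~\ref{l:local} we have a structure tree, and later rounds preserve this property.
\end{proof}

For $V=F$ we can start from $T_0$. Apply this to the pattern of the generators of some short subgroups. The edges of weight zero give a splitting whose vertex groups form the smallest free factor system carrying those subgroups. So this system is short and can be computed.

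\subsection{Minimum cuts}
Let $\kappa$ be the least weight of a cut for a pattern. A cut of weight $\kappa$ is a \emph{minimum cut}. Let $S$ consist of the edges of weight $\kappa$ in an $F$-invariant structure tree. Every minimum cut lies in the span of $S$. The \emph{Whitehead graph} at a vertex of $S$ has the directions as vertices, and an edge for each line through the vertex.

\begin{lemma}\label{l:dichotomy}
If $\kappa>0$, then one of the following holds.
\begin{enumerate}
\item[(a)] Some minimum cut crosses no other. The splitting formed by all such cuts is short and can be guessed.
\item[(b)] $\kappa=2$, and each Whitehead graph of $S$ is a circle or a disjoint union of bi-infinite paths.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a minimum cut $A$ crosses no other. It is nested with $S$ and lies in its span, so one side is a finite union of directions at a vertex $v$. These lie in distinct $F_v$-orbits, since $A$ is nested with its translates. They are connected in the Whitehead graph, since otherwise $c(A)\ge2\kappa$. So $A$ is specified by boundedly many turns of lines of the pattern. This gives (a).

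Now suppose that every minimum cut crosses another. By \eqref{e:sub}, the corners of crossing minimum cuts are minimum cuts, no line joins opposite corners, and $\kappa/2$ lines join adjacent corners.

A \emph{division} of a side $X$ of a minimum cut is a partition $X=X_1\sqcup X_2$ into minimum cuts. Then $\kappa/2$ lines join any two of $X_1,X_2,X^c$. Any two divisions of $X$ split the lines leaving $X$ in the same way. This is clear by counting if they are nested. If they cross, each of the four pieces of $X$ is opposite to a corner containing $X^c$, so no line leaves $X$, which is absurd. A minimum cut crossing $X$ divides both $X$ and $X^c$, and splits the lines in the same way on both sides. Thus the lines crossing a minimum cut form two well-defined \emph{lanes}. In a division, the lines joining $X_1$ to $X_2$ form a lane of each.

Fix a vertex $v$. A \emph{block} is a side of a minimum cut that is a finite union of directions at $v$, or the complement of one. A block $X$ with at least two directions has a division into blocks. To see this, take a minimum cut $Y$ crossing $X$. It splits finitely many directions in $X$. If $H$ is one of them, both $Y\cup H$ and $Y\setminus H$ are minimum cuts, and one of them still crosses $X$. Repeat until no direction in $X$ is split.

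It follows by induction that a finite block is a path of directions in which consecutive directions share a lane, the lanes of the block being the unused lanes of its two ends. If its complement has at least two directions, dividing the complement lengthens the path. So if $v$ has finite valence, the directions form a cycle. Otherwise every direction lies on an infinite path. This path has no endpoint, because distance to an endpoint would be $F_v$-invariant and there are finitely many orbits of directions.

Every lane of an edge therefore continues at both endpoints as a lane of another edge. The lines of a lane follow the same bi-infinite path in $S$, so they coincide. Hence $\kappa=2$ and (b) holds.
\end{proof}

\begin{cor}\label{c:structure}
A short $V$-invariant structure tree for a pattern can be guessed.
\end{cor}

\begin{proof}
By Proposition~\ref{p:structure} we only need a short $V$-tree with finite stabilizers. Apply Lemma~\ref{l:dichotomy} to $c_0$. By Lemma~\ref{l:rich} we have $\kappa>0$ and we are in case (a). This gives a $V$-invariant splitting whose vertex groups have smaller rank. By induction they act on short trees with finite stabilizers; in rank at most one, use a point or a line. The finite edge groups fix points in these trees, so we can blow up the vertices.
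\end{proof}

\section{Whitehead problems}\label{s:W}

\begin{definition}
A \emph{Whitehead problem} consists of groups $V,V'$ graded by $\Z/K$ and lists of tuples $\tau_i$ in $V$ and $\tau_i'$ in $V'$. We require that $\langle\tau_i\rangle\cap F$ be non-cyclic for all but boundedly many $i$. A \emph{solution} is an isomorphism $\theta$ together with elements $\gamma_i\in F'$ such that $\theta(\tau_i)=\gamma_i\tau_i'\gamma_i^{-1}$. The solutions for $V'=V$ and $\tau'_i=\tau_i$ form a group $\A$, which acts simply transitively on the set of solutions.
\end{definition}

\begin{remark}\label{r:points}
We may also allow points, a prescribed bijection $O/F\to O'/F'$, and a short list of conditions $\theta[x,y]=[x',y']$. The translates of these links form a graph on $O$ with boundedly many orbits of components. In one component, choose representatives $o_j$ of the $V$-orbits that are joined by a tree of links, and choose $o'_j$ correspondingly. Then $\theta(o_j)=\gamma o'_j$ for a single $\gamma\in F'$. Each remaining link translates to $(o_j,go_l)$, and its condition becomes $\theta(g)=\gamma g'\gamma^{-1}$. Generators of the point stabilizers give conditions of the same form. So each orbit of components amounts to one tuple.
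\end{remark}

\begin{prop}\label{p:W}
\begin{enumerate}
\item If a Whitehead problem has a solution, then a short solution can be computed after boundedly many guesses.
\item There are boundedly many short elements of $\A$ whose images span $H_1(\A;\Q)$.
\end{enumerate}
\end{prop}

We first select a splitting along which to cut. We use the theorem of Dahmani and Guirardel \cite[Theorem 4]{DG} that the automorphisms of a hyperbolic group which restrict to a conjugation on each of finitely many finitely generated subgroups form a finitely generated group.

\begin{lemma}\label{l:select}
Suppose that $V$ has rank at least two. One can guess a short $V$-invariant splitting $S$ with the following property. There is a subgroup $\E<\A$, with boundedly many short generators, such that for every solution $\theta$ there is $\alpha\in\E$ for which $\theta\alpha(S)$ is short and can be guessed.
\end{lemma}

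\begin{proof}
Let $\cL$ be the union of the patterns of the Schreier generators of the groups $\langle\tau_i\rangle\cap F$. Define $\cL'$ by the same words, so that every solution takes $\cL$ to $\cL'$. In case (a) of Lemma~\ref{l:dichotomy}, take the splitting given there and $\E=1$.

In the other cases, let $S$ be the set of edges of weight $\kappa$ in a $V$-invariant structure tree $T$. Subdivide any inverted edges. The set $\cP$ of infinite vertex stabilizers of $S$ is determined by the span of the minimum cuts. So every solution takes $\cP$ to $\cP'$.

\medskip\noindent\emph{The case $\kappa=0$.}
By Serre's lemma every tuple is elliptic in $S$. Let $\E$ be the group of automorphisms that restrict to conjugation by an element of $F$ on each vertex stabilizer. It has finite index in a group to which \cite{DG} applies. There are finitely many isomorphism types of triples $(V,T,S)$. A spanning tree of $T/F$ gives a short identification with a fixed model of the type. Generators of $\E$ can be fixed for each model, so they are short.

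Consider the automorphisms of $(V,\cP)$ that act trivially on three finite sets: the $F$-classes in $\cP$, the $F$-classes of torsion elements, and the $F$-classes of pairs consisting of a member of $\cP$ and a torsion element in it. They form a subgroup of finite index. For each pair of models, fix a finite list of isomorphisms representing its cosets. Then $\theta=\theta_0\beta$, with $\theta_0$ on the list and $\beta$ in the subgroup.

For each vertex $v$, some $F$-conjugate $\beta_v$ of $\beta$ preserves $V_v$ and acts on each incident edge group, which is finite cyclic, as conjugation by an element of $F_v$. So the $\beta_v$ assemble to an automorphism $\hat\beta$ preserving $S$. Now $\alpha=\beta^{-1}\hat\beta$ lies in $\E$, and $\theta\alpha(S)=\theta_0(S)$.

\medskip\noindent\emph{Case (b) of Lemma~\ref{l:dichotomy}.}
By Lemma~\ref{l:rich}, each tuple either is elliptic in $S$ or stabilizes a line of $\cL$. Consider the equivalence relation on edges generated by being crossed by a common line. Each class spans a subtree $Y$, and two such subtrees meet in at most one vertex, which has infinite valence. The subtrees and the vertices of infinite valence are the vertices of a bipartite $V$-tree $\hat S$. Its edge stabilizers are two-ended, since each is the stabilizer of a bi-infinite path in a Whitehead graph.

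The tree $\hat S$ depends only on $\cL$. Indeed, write a minimum cut as a sum of edges and group the terms by subtree. The resulting cuts are crossed by disjoint sets of lines, so only one is nontrivial. Thus the subtrees $Y$ correspond to the classes of lines under the relation generated by crossing a common minimum cut. Moreover $Y$ is adjacent to $v$ exactly when their stabilizers have infinite intersection. Hence solutions take $\hat S$ to $\hat S'$.

Let $Q$ be the stabilizer of $Y$. Call a subgroup of $Q$ \emph{peripheral} if it is finite, or is the stabilizer of a line in $Y$, or is an infinite vertex stabilizer for $Y$. The graph $Y/(Q\cap F)$ has bounded size, its vertex groups are trivial or translate a bi-infinite path of directions, and each edge is crossed twice by lines. So there are finitely many types of $(Q,Y,\text{lines in }Y)$. Following the lines gives a short identification with a fixed model.

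The automorphisms of $Q$ that are $(Q\cap F)$-conjugations on all peripheral subgroups form a finitely generated group. It has finite index among those preserving the peripheral subgroups, because two-ended groups have finite outer automorphism groups. Each of them extends across $\hat S$ to an automorphism of $V$ that is an $F$-conjugation on the other vertex groups, and hence on every tuple. Let $\E$ be generated by these extensions.

As in the previous case, after composing $\theta$ with an element of $\E$ we may assume that its restriction to each $Q$ is, up to $F'$-conjugation, a member $\theta_0$ of a fixed finite list. Then $\theta(S)$ is obtained from $\hat S'$ by replacing each $Y'$ with $\theta_0(Y)$ and collapsing the old edges. The attaching points are unique, because the edge groups of $\hat S'$ are infinite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:W}]
We induct on the rank. In rank zero the groups are finite cyclic. In rank one, $V=\langle a,s\rangle$ and $\theta$ has the form $a\mapsto a'^{\pm1}$, $s\mapsto a'^ys'$. If $s$ commutes with $a$, then $y$ is determined by the power of $s$ that lies in $F$. Otherwise only the parity of $y$ matters up to $F'$-conjugation. Each $\gamma_i$ is then found from linear equations, and both assertions follow.

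Assume that the rank is at least two. By Lemma~\ref{l:select} we may guess $S$ and $S'$, and look only for solutions taking $S$ to $S'$. Subdivide inverted edges and guess the isomorphism of quotient graphs. We attach each tuple $\tau$ to the tree.

If $\langle\tau\rangle$ is elliptic and infinite, it fixes a unique vertex, and we assign $\tau$ to that vertex. If it is finite, choose a fixed vertex $v$ and guess $\theta(\tau)$ up to $F'_{v'}$-conjugacy. There are boundedly many possibilities. They, and short conjugators to $\tau'$, are read off from short trees with finite stabilizers for $V'$ and $V'_{v'}$.

Otherwise choose a hyperbolic element $g$ of $\langle\tau\rangle\cap F$, of length at most two in the Schreier generators. We find an edge $e$ on its axis, and a corresponding edge $e'$. If some entry of $\tau$ does not preserve the axis, take the edge following the projection of the translated axis. If some entry reverses the axis, take the edge following its fixed point. These choices are preserved by solutions. In the remaining case all entries commute with $g$. We choose any $e$, and guess $e'$ modulo $g'$; this happens for boundedly many tuples. The condition on $\tau$ becomes $\theta[e,xe]=[e',x'e']$ for all entries $x$.

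By Lemma~\ref{l:cut} and Remark~\ref{r:points}, we now have one Whitehead problem for each orbit of vertices. These have smaller rank, and short solutions of them assemble to a short solution. This proves (1).

For (2), the kernel of $\A\to\Aut(V)$ is the product of the centralizers of the tuples in $F$. All but boundedly many of these are trivial. If $\langle\tau\rangle$ is infinite, its centralizer is trivial or generated by a root of a short element. If $\langle\tau\rangle$ is finite, a short element conjugates it into a vertex stabilizer of a fixed model of $V$, where generators of its centralizer can be fixed in advance. So the kernel has boundedly many short generators, as does the group of conjugations by $F$.

Lemma~\ref{l:select}, applied with $V'=V$, shows that $\A$ is a finite union of sets $\alpha_j\A_S\E$, where $\A_S$ is the stabilizer of $S$. So $\A_S$ and $\E$ together span $H_1(\A;\Q)$. The elements of $\A_S$ that preserve the finitely many choices made above form a subgroup of finite index. Modulo the two normal subgroups just described, it is a quotient of the product of the groups $\A$ of the vertex problems. Now apply the induction hypothesis.
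\end{proof}

\section{Short invariant splittings}\label{s:short}

Let $G$ be a suspension. Fix a lift $t_0$, acting on $F$ as $\Phi_0$. A lift $t=zt_0$ acts on the vertices of $T_0$ by $t\cdot x=z\Phi_0(x)$. This is a quasi-isometry whose constants are short and independent of $z$.

\begin{prop}\label{p:gap}
If $F$ has rank $r\ge2$, it has a short one-edge free splitting that is invariant under the lifts.
\end{prop}

\begin{proof}
Consider graphs $\Delta$ with a homotopy equivalence to the rose $T_0/F$ that takes each edge to an edge or a vertex. Edges of the second kind are \emph{degenerate}. Call an edge \emph{invariant} if collapsing its complement gives a nontrivial invariant splitting. Some $\Delta$ has an invariant edge: use the top edge of a CT. Among all such $\Delta$, minimize the number $L$ of nondegenerate edges. It suffices to show that $L$ is short, so assume $L>r$.

\emph{No invariant edge of a minimizer is nondegenerate.} Suppose that $E$ is one. Collapse the degenerate edges. Since $L>r$, two edges can be folded. If one of them is $E$, first subdivide $E$ and make its far half degenerate; that half is invariant. The fold now takes place in the complement of an invariant edge and lowers $L$, a contradiction.

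So let $E$ be invariant and degenerate. Collapse the other degenerate edges and remove vertices of valence one. By minimality, the complement $Y$ of $E$ is immersed in the rose. It has no vertex of valence one, since the edge at such a vertex would be invariant. Thus $Y$ is the union of the core graphs of the vertex groups of the splitting $S$ dual to $E$. For each vertex $v$ of $S$, the corresponding component over $Y$ is the minimal subtree $T_v\subset T_0$ of $F_v$.

Let $t$ be the lift fixing an edge $\tilde E=vw$ of $S$. The tree $Z=T_v\cap T_w$ is finite and nonempty, and $t\cdot Z$ lies in a short neighborhood of $Z$. The composite of $t$ with projection to $Z$ has a fixed point. So $t$ moves some vertex $x\in Z$ a short distance. Reattach both ends of $\tilde E$ at $x$, equivariantly. This changes neither $S$ nor $L$.

Call a vertex of $T_u$ \emph{special} if it is a branch point or an attaching point of an edge of $S$ at $u$. There is a short $B$, at least the cancellation constant, with the following property. The maps $t^{\pm1}$ take special vertices of $T_u$ to within $B$ of special vertices of $T_{t^{\pm1}u}$, and attaching points to within $B$ of the corresponding attaching points. For branch points this holds because they are medians of points of $\partial F_u$. For attaching points it follows from the choice of $x$ and equivariance.

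The special vertices divide $Y$ into at most $3r$ arcs. Let $\lambda$ be a Lipschitz constant for $t^{\pm1}$, and put $D_i=(10\lambda)^iB$. For some $i\le3r$, no arc has length in $(D_i,D_{i+1}]$. Suppose that some arc is longer than $D_{i+1}$. Collapse the arcs of length at most $D_i$, and call the resulting vertices of $T_u$ \emph{clusters}. Special vertices at distance at most $D_{i+1}$ lie in one cluster. Therefore $t$ and $t^{-1}$ induce mutually inverse maps on clusters. By bounded cancellation these maps preserve betweenness, and they respect the attaching points.

So $t$ acts on the splitting dual to $E$ and the remaining arcs. The one-edge splitting dual to such an arc is periodic, and hence invariant by (C5). This gives a nondegenerate invariant edge, a contradiction. Thus every arc has length at most $D_{3r+1}$, and $L$ is short.
\end{proof}

\begin{lemma}\label{l:bounds}
\begin{enumerate}
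\item If $j$ is short, so is $\Phi_0^j$. Hence products of a short number of short elements of $G$ are short.
\item If $s\ne t$ are short lifts and $s^{-j}t^j$ is short, then $j$ is short. In particular $s^j\ne t^j$ for $j\ne0$.
\item A short lift $t$ has short $\Fix(t)$. Short lifts that are $F$-conjugate are conjugate by a short element of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on the rank. In rank at most one the lifts commute with $F$ and everything is clear. Otherwise let $S$ be given by Proposition~\ref{p:gap}. Each edge $e$ is fixed by a unique lift $t_e$.

(1) Up to a short inner automorphism, $\Phi_0$ preserves the vertex groups and multiplies the stable letter, if there is one, by short elements of them. Apply the induction hypothesis.

(2) Put $x=s^{-j}t^j$. For a base vertex $v_0$, the distance between $s^jv_0$ and $t^jv_0$ is short. Suppose that $s$ or $t$ is hyperbolic and that $|j|$ exceeds a suitable short bound. Then the translation lengths agree, and the axes overlap coherently in more than one period. So $s^{-1}t\in F$ fixes an edge, contrary to $s\ne t$.

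If $s$ and $t$ fix a common vertex, they fix a short one, and we apply induction there. Otherwise let $[v,w]$ be the bridge from the fixed set of $s$ to that of $t$, and let $e$ be its first edge. The geodesic from $v$ to $xw=s^{-j}w$ begins with $s^{-j}e=(s^{-j}t_e^j)e$. Since $x$ is short, so is $s^{-j}t_e^j\in F_v$. As $s\ne t_e$, we can apply induction in $G_v$.

For the last assertion, $s^j=t^j$ would give $s^{-kj}t^{kj}=1$ for all $k$.

(3) Suppose first that $t$ is elliptic, with fixed tree $X$. Two edges of $X$ differ by an element of $\Fix(t)$, so $X/\Fix(t)$ has at most one edge. Let $v$ be a short vertex of $X$. An edge of $X$ at $v$ has the form $ge$, where $e$ is one of at most two short edges at $v$ and $g\in F_v$ conjugates $t_e$ to $t$. By induction $g$ can be taken short. So $X$ has a short fundamental domain. The group $\Fix(t)$ is generated by the fixed subgroups at its vertices and at most one short stable letter, so it is short by induction. If $t=gsg^{-1}$ and $s$ fixes a short vertex $w$, we may multiply $g$ by an element of $\Fix(t)$ to make $gw$ short. Then we apply induction at that vertex.

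Now let $t=gsg^{-1}$ be hyperbolic, and let $e$ be a short edge on the axis of $s$. Then $ge=t^je_1$ for some $j$ and some short edge $e_1$ on the axis of $t$. Let $g_0\in F$ be the short element with $g_0e=e_1$. Put $q=t_{e_1}$ and $s_1=g_0sg_0^{-1}$. Then $g=t^jq^{-j}g_0$. Hence $t=q^{-j}s_1q^j$, that is,
\[ts_1^{-1}=q^{-j}(s_1qs_1^{-1})^j.\]
By (2), either $j$ is short, and then so is $g$, or $s_1$ commutes with $q$. In the second case $t=s_1$, and $g_0$ is a short conjugator.

Finally, $\Fix(t)$ acts freely on the axis, so it is cyclic. If it contains $g\ne1$, apply the preceding argument with $s=t$. Either $g$ is short, or $tq^{-1}$ is a short nontrivial element of $\Fix(t)$. A generator is a root of this short element.
\end{proof}

Next we turn these bounds into algorithms, following the idea of \cite{GT}. Form the graph whose vertices are the lifts, with an edge labeled $a$ from $t$ to $a^{-1}ta$ for each basis element $a$. The component of $t$ is $T_0/\Fix(t)$. A vertex $x$ of $T_0$ \emph{points along} the first edge of $[x,t\cdot x]$, if $t\cdot x\ne x$. This descends to the graph: $zt_0$ points along the first letter of $z$. Following the pointers gives \emph{flow lines}.

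An edge is \emph{repelling} if neither end points along it. If the edge from $zt_0$ to $z_1t_0$ labeled $a$ is repelling, then $\Phi_0(a)=z^{-1}az_1$ without cancellation. So the repelling edges form a short computable list.

Consider a reduced path without repelling edges. If one of its edges is not pointed along from its initial end, then it and all later edges are pointed along backwards. So the path is the union of two flow lines, one from each end. Let $\D_M$ be the union of the repelling edges and the flow lines of length $M$ from their ends. It can be computed when $M$ is short.

\begin{lemma}\label{l:GT}
Let the rank be at least two.
\begin{enumerate}
\item For short lifts $s$ and $t$, one can compute $\Fix(t)$, decide whether $s$ and $t$ are $F$-conjugate, and compute a conjugator.
\item Every principal lift is $F$-conjugate to an end of a repelling edge.
\item Let $t$ be such an end. Let $A$ be a conjugate of a given short subgroup, such that $t$ normalizes $A$ and $\partial A$ contains an attractor of $t$. Then $A$ can be guessed up to conjugation by $\Fix(t)$.
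\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{l:bounds}(3), the relevant paths have length at most some short $M$. They lie in the union of $\D_M$ with the flow lines of length $M$ from $s$ and $t$.

(2) Far out on a ray to an attractor, the vertices point outwards \cite[Proposition I.1]{GJLL}. Let $\rho$ be the rank of $\Fix(t)$ and $q$ the number of orbits of attractors. By (C3), $\rho+q\ge2$. Take a finite connected subgraph of $T_0/\Fix(t)$ that carries the fundamental group and has $q$ vertices pointing out of it. It has $\rho-1$ more edges than vertices, so one of its edges is repelling.

(3) Let $\xi\in\partial A$ be an attractor. After conjugating $A$ by an element of $\Fix(t)$, the ray $[1,\xi)$ projects to a geodesic ray in $T_0/\Fix(t)$. It contains the projection $y$ of $1$ to the minimal subtree of $A$. Since $t$ preserves $\partial A$ and moves $1$ a short distance, it moves $y$ a short distance. So $y^{-1}ty$ is short.

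By Lemma~\ref{l:bounds}(3), the vertex $y$ and all repelling edges of the ray lie in a short initial segment. The ray is covered by its repelling edges and by flow lines from their ends or from $1$, because it eventually points outwards. So the image of $[1,y]$ lies in $\D_M$ for a short $M$. Guess the image of $y$. A path to it in $\D_M$ gives $y$ modulo $\Fix(t)$. Guess also the vertex under $y$ in the core graph of the given subgroup. These data determine $A$.
\end{proof}

\section{Natural trees}\label{s:trees}

Let $G$ be a suspension of rank at least two. Its \emph{degree} $d$ is the largest degree of growth of a conjugacy class under the lifts. A tree attached to $G$ is \emph{natural} if isomorphisms of suspensions induce isomorphisms of the trees. It is \emph{acylindrical} if the fixed sets of nontrivial elements have bounded diameter.

By (C4) and Lemma~\ref{l:GT} we can compute $\F_0$. It is proper exactly when $d\ge2$.

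\begin{prop}\label{p:S}
If $d\ge2$, there is a natural acylindrical $G$-tree $S$ without inversions, which is short and can be guessed. The fiber acts freely on edges, and the vertex groups are suspensions of smaller rank. Each edge is fixed by a lift. The fixed set of an elliptic lift has a vertex as its center.
\end{prop}

\begin{proof}
Take a CT, and let the degree of an edge be the degree of growth of its iterates. If $E$ has higher order, the terms of $u_E$ have smaller degree than $E$. So the subgraph $\Gamma^-$ of edges of degree less than $d$ is invariant. By (C2), its free factor system $\F^-$ carries exactly the classes of degree less than $d$. Hence $\F^-$ is natural. Let $\cP$ be the set of subgroups representing its components.

Collapsing the components over $\Gamma^-$ gives an invariant free splitting $S_0$. A lift fixes an edge of $S_0$ exactly when it fixes the initial vertex of the corresponding edge over $\Gamma$. Nielsen paths lie in $\Gamma_0$. So the edges of $S_0$ fixed by a lift $t$ all issue from one vertex, whose stabilizer contains $\Fix(t)$. A vertex with trivial stabilizer comes from a tree of fixed edges, and all its edges are fixed by one lift.

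Call $t$ a \emph{top lift} if it normalizes at least two members of $\cP$, or equivalently fixes an edge of $S_0$. Define its \emph{center} to be the member of $\cP$ containing $\Fix(t)$ if $\Fix(t)\ne1$, and a new vertex otherwise. The vertices of $S$ are the members of $\cP$ and these new vertices. For each top lift $t$, and each $A\in\cP$ other than its center that is normalized by $t$, there is an edge joining $A$ to the center of $t$. This is a collapsed tree of cylinders \cite{GL}, and it is natural by definition.

The graph $S$ is obtained from $S_0$ as follows. Whenever $\Fix(t)=1$ and the edges fixed by $t$ issue from a vertex with nontrivial stabilizer, pull them off along a new edge. So $S$ is a tree and $F$ acts freely on its edges. If a nontrivial element fixes edges belonging to $t$ and to $t_1$, then $t$ and $t_1$ have a common power. So $t=t_1$ by Lemma~\ref{l:bounds}(2). This proves acylindricity. The fixed set of a top lift is the star of its edges about its center.

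It remains to guess $S$. Let $\Gamma_j$ be obtained from $\Gamma_0$ by adding the first $j$ higher order edges, in order of degree. Suppose that its free factor system $\F_j$ is known and short. Let $E$ be a higher order edge outside $\Gamma_j$ with $u_E\subset\Gamma_j$. Let $t$ fix the initial vertex of a lift of $E$. Let $A_1$ and $A_2$ be the stabilizers of the components over $\Gamma_j$ at its initial and terminal ends. Both are normalized by $t$, we have $\Fix(t)<A_1$, and $\partial A_2$ contains an attractor of $t$.

If $A_1\ne1$ and $\Fix(t)=1$, then $\partial A_1$ also contains an attractor. Indeed, the component $C$ of the fixed subgraph at the initial vertex of $E$ is then a tree, at which no linear edge starts. It suffices to find a higher order edge of $\Gamma_j$ starting in $C$. If there is none, then some non-fixed edge of $\Gamma_j$ ends in $C$, since $A_1\ne1$. Take the lowest such edge $E_1$. The nontrivial closed path $u_{E_1}$ cannot leave the tree $C$, a contradiction.

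So by Lemma~\ref{l:GT} we can guess $t$, and then $A_1$ and $A_2$ up to conjugation by $\Fix(t)$. If $\Fix(t)\ne1$, it determines $A_1$. Now let $E$ be the next edge. If $A_1=1$, then $\F_{j+1}=\F_j$. Otherwise $\F_{j+1}$ is the smallest free factor system carrying $\F_j$ and $\langle A_1,A_2\rangle$, by malnormality of free factors. The group $\langle A_1,A_2\rangle$ is unaffected by the ambiguity, and we can compute this system. After boundedly many steps we reach $\F^-$. Applying the same guesses to $\Gamma^-$ and each edge of degree $d$ gives the graph of groups $S/F$. The action of $G$ is by conjugation.
\end{proof}

Now suppose that $d\le1$. By (C3), a lift $t$ is principal exactly when $\Fix(t)$ has rank at least two. Let $U$ be the bipartite graph whose \emph{black} vertices are the principal lifts, and whose \emph{white} vertices are the maximal cyclic subgroups $\langle a\rangle<F$ fixed by at least two principal lifts. Join $t$ to $\langle a\rangle$ if $a\in\Fix(t)$. A \emph{black turn} is a pair of distinct edges at a black vertex.

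\begin{prop}\label{p:U}
$U$ is a natural acylindrical $G$-tree, which is short and can be computed. Each black turn has trivial stabilizer in $F$ and is fixed by a lift. An elliptic lift has the form $xt$, with $t$ principal and $x\in\Fix(t)$.
\end{prop}

\begin{proof}
This is the tree of a Dehn twist; compare \cite{CL,AM}. In the language of \cite[Section 4]{FH}, the black vertices of $U/F$ are the components of the eigengraph, its white vertices are the twist paths, and its edges are the lifts of twist paths to circuits in the eigengraph. The eigengraph consists of the fixed subgraph with one lollipop for each linear edge. Attach an annulus from the circle of each lollipop to the one lift of its twist path that lies in no lollipop. Collapsing these annuli gives $\Gamma$. So this graph of spaces has fundamental group $F$, and $U$ is its Bass--Serre tree.

Lemma~\ref{l:GT} gives the classes of principal lifts and their fixed subgroups. Pullbacks of Stallings graphs give the white vertices and the edges. Distinct edges at $t$ have distinct maximal cyclic stabilizers in $F$, and both are fixed by $t$. So an element fixing two black turns has a power in common with both central lifts, and acylindricity follows from Lemma~\ref{l:bounds}(2).

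A lift fixing a black vertex $t$ commutes with $t$. A lift fixing $\langle a\rangle$ differs from an adjacent black vertex by a power of $a$. This proves the last assertion.
\end{proof}

\section{Linked problems}\label{s:linked}

\begin{definition}\label{d:linked}
A \emph{linked problem} has the following data.
\begin{itemize}
\item Boundedly many pairs $(G,O),(G',O')$ of suspensions with nonempty point sets, each with an equivariant bijection $O/F\to O'/F'$.
\item Boundedly many integer unknowns $k_1,\dots,k_q$, the \emph{shifts}, and a short list of linear equations in them with short coefficients.
\item A short list of conditions $\theta[x,y]=f^{k_j}[x',y']$, where the links are short.
\end{itemize}
A \emph{solution} consists of values of the shifts and, for each pair, an isomorphism $\theta$ inducing the given bijection, satisfying all the equations and conditions.
\end{definition}

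\begin{prop}\label{p:linked}
If a linked problem has a solution, then a short solution can be computed after boundedly many guesses.
\end{prop}

\begin{prop}\label{p:linear}
Proposition~\ref{p:linked} holds when all the suspensions have rank at least two and degree at most one, and $t_o$ is principal for every point $o$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:aut} (assuming Proposition~\ref{p:linked})]
We may assume $n\ge2$. Let $G=F_n\rtimes_\Phi\langle s\rangle$ and $G'=F_n\rtimes_\Psi\langle s'\rangle$. An automorphism of $F_n$ conjugates $\phi$ to $\psi$ exactly when it extends to an isomorphism $G\to G'$. Such an isomorphism takes principal lifts to principal lifts. By Lemma~\ref{l:GT}(2), we can guess a principal lift $t$ and a lift $t'$ that is $F'$-conjugate to its image. Take $O=G/\langle t\rangle$ and $O'=G'/\langle t'\rangle$, with no links. This proves Theorem~\ref{t:main}.

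For Theorem~\ref{t:aut}, take $O=G/\langle s\rangle$ and $O'=G'/\langle s'\rangle$, with base points $o$ and $o'$. Impose $\theta[o,u_io]=[o',v_io']$, using a shift set equal to zero. Normalize a solution so that $\theta(o)=o'$.
\end{proof}

One linked problem \emph{reduces} to another if, for correct guesses, solvability of the first implies that of the second, and a short solution of the second yields a short solution of the first.

\begin{lemma}\label{l:eliminate}
Let $(G,O)$ be part of a linked problem, of rank at least two, and let $X$ be its natural tree $S$ or $U$. The problem reduces to one with the same groups in which $t_o$ is elliptic in $X$ for all $o\in O$.
\end{lemma}

\begin{proof}
Suppose that $t_o$ is hyperbolic. By acylindricity and the absence of torsion, the stabilizer of its axis is cyclic. So $t_o$ is the only lift with this axis. Let $s$ be the generator of positive height of the stabilizer of $o$. Let $o'$ lie in the matching $F'$-orbit, define $s'$ likewise, and write $t=t_{o'}$.

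Choose an edge $e$ of the axis if $X=S$, or a black turn $e$ on it if $X=U$. Let $t_e$ be the lift fixing $e$. A solution, normalized so that $\theta(o)=o'$, satisfies $\theta(e)=t^ye'$ for some integer $y$ and some $e'$ in a fixed fundamental domain of the axis of $t$. Guess $e'$, and make $y$ a new shift. Add the orbits $G/\langle t_e\rangle$ and $G'/\langle t_{e'}\rangle$ of new points $x$ and $x'$. The solution extends to them so that
\begin{equation}\label{e:flag}
\theta[o,x]=f^y[o',x'].
\end{equation}
This implies
\begin{equation}\label{e:period}
\theta[x,sx]=f^y[x',s'x'].
\end{equation}
Conversely, suppose that $\theta$ is defined on $G$ and $Gx$ and satisfies \eqref{e:period}. Normalize it so that $\theta(x)=t^yx'$. Then $s'^{-1}\theta(s)$ has height zero and fixes a point, so $\theta(s)=s'$. Thus $\theta(o)=o'$ defines an extension satisfying \eqref{e:flag}. We impose \eqref{e:period}, and it remains to remove $Go$ from the other conditions.

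After translation such a condition reads $\theta[o,p]=f^k[o',p']$. With the above normalization this says $\theta(p)=t^kp'$. If $t_p=t_o$, then $f$ fixes $[o,p]$ and must fix $[o',p']$. We then replace $k$ by $y$ in this condition, and put $\delta=0$.

Otherwise the axis or fixed set of $t_p$ has compact projection to the axis of $t_o$. By acylindricity it is short and can be computed. Let $\pi(p)$ be its first vertex. The signed distance from $e$ to $\pi(p)$ equals that from $t^ye'$ to $t^k\pi(p')$. This determines $k-y$ as a short integer $\delta$, and we add the equation $k-y=\delta$.

In both cases, given \eqref{e:flag}, the condition is equivalent to
\[\theta[x,p]=f^k[t^{-\delta}x',p'].\]
This link is short by Lemma~\ref{l:bounds}(1). If $p\in Go$, repeat the argument at the other end. Now delete $Go$ and $G'o'$. The lift $t_x=t_e$ is elliptic, so we have removed one hyperbolic orbit. Repeat for the others.
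\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:linked} (assuming Proposition~\ref{p:linear})]
Suppose that some $G$ has degree at least two. Guess $S$ and $S'$, and apply Lemma~\ref{l:eliminate}. Locate each point $o$ at the center of the fixed set of $t_o$, which can be found using Lemma~\ref{l:GT}(1). Every solution respects the trees and the locations. Guess the isomorphism of quotient graphs and apply Lemma~\ref{l:cut}. Each condition on a link becomes a short list of conditions on its turns, all with the same shift. This replaces $G$ by boundedly many suspensions of smaller rank. After boundedly many such steps, all degrees are at most one.

Next apply Lemma~\ref{l:eliminate} to $U$, for each $G$ of rank at least two. Then $t_o=xt$, with $t$ principal and $x\in\Fix(t)$. In rank at most one, all lifts commute with $F$.

Enlarge each groupoid by freely adjoining two loops at each object, permuted by $\chi(G)$ as the objects are. Do the same on the primed side, and require $\theta$ to match the new loops. A solution of the old problem extends. A solution of the new problem descends to the old one when the new loops are killed. So this is a reduction.

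A new generator $z$ at $o$ is fixed by $t_o=xt$, so $t^jzt^{-j}=x^{-j}zx^j$. Since distinct principal lifts diverge only linearly when $d\le1$, the degree is still at most one. The same is clear when the old rank is at most one. Each $t_o$ now fixes a subgroup of rank two, so it is principal. Apply Proposition~\ref{p:linear}.
\end{proof}

\section{Proof of Proposition~\ref{p:linear}}\label{s:linear}

We describe the argument for one pair $(G,O),(G',O')$. Several pairs are treated together by taking products, since they interact only through the shifts. Compute $U$ and $U'$, and guess the isomorphism $U/F\to U'/F'$ induced by a solution. Locate each point $o$ at the black vertex $t_o$.

\subsection{White vertices}
Choose a white vertex $w=\langle a\rangle$ in each $G$-orbit, and $w'$ in the matching $F'$-orbit. Write $G_w=\langle a,s\rangle$. Up to $F'$-conjugation, a solution restricts to an isomorphism
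\[\theta_w:\quad a\mapsto a'^{\pm1},\qquad s\mapsto a'^ys'.\]
If $s$ inverts $a$, we can conjugate so that $y\in\{0,1\}$. If $s$ commutes with $a$, then $y$ is determined, because each black neighbor $t\in G_w$ of $w$ must go to the matching neighbor of $w'$. So we can guess $\theta_w$.

For each $G$-orbit of edges choose a representative $\epsilon=(t,w)$, with $w$ as above, and let $\epsilon'$ be the matching edge at $w'$. Add the orbit $G/\langle t\rangle$ of a new point $p_\epsilon$. We say that $gp_\epsilon$ lies \emph{over} $g\epsilon$, and locate it at the black end of that edge. Let $P$ be the set of new points, and $P_w$ the set of those over edges at $w$. Extend $\theta_w$ to $P_w$ by $p_\epsilon\mapsto p_{\epsilon'}$. A solution extends to $P$ so that
\begin{equation}\label{e:white}
\theta[p,q]=[\theta_wp,\theta_wq]\qquad\text{for all }p,q\in P_w.
\end{equation}

Let $O_t$ be the set of points of $O\cup P$ located at a black vertex $t$. The groupoid of $(G,O\cup P)$ is the amalgam of the black and white groupoids over those of the edges. So an isomorphism satisfying \eqref{e:white} is the same as a family of isomorphisms of the pairs $(G_t,O_t)$, one for each orbit of black vertices, that satisfy \eqref{e:white} for points over a common edge. These amount to boundedly many conditions on links.

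The lift $t$ is central in $G_t$ and fixes $O_t$ pointwise. The group $V_t=G_t/\langle t\rangle$ is graded by $\Z/K$, and $G_t$ is the fiber product of $V_t$ and $\Z$ over $\Z/K$. So isomorphisms of $(G_t,O_t)$ are the same as isomorphisms of $(V_t,O_t)$.

\subsection{Exponents}
Consider a condition $\theta[o,p]=f^k[o',p']$. Choose a point over each edge of the geodesic in $U$ from $t_o$ to $t_p$. This gives a chain from $o$ to $p$ in which \emph{black pairs}, located at one black vertex, alternate with \emph{white pairs}, lying over edges at one white vertex. The primed geodesic must have the matching image in $U'/F'$. Choose the primed chain in the matching $F'$-orbits.

For $x\in P$, let $a_x$ generate the stabilizer in $F$ of the edge under $x$, with signs on the two sides matched by the maps $\theta_w$. For $x\in O$ put $a_x=1$. The points over one edge that lie in one $F$-orbit form a single $\langle a_x\rangle$-orbit, and $f$ fixes the orbit of each black pair. So a solution satisfies, for every black pair $(x,y)$,
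\begin{equation}\label{e:black}
\theta[x,y]=[a_{x'}^{u}x',\,a_{y'}^{v}y']\qquad\text{for some }u,v\in\Z.
\end{equation}
Call $\theta$ \emph{admissible} if it satisfies \eqref{e:white} and all the conditions \eqref{e:black}. The exponents at points of $P$ are unique, because distinct edges at a black vertex have stabilizers in $F$ with trivial intersection. Collect them in a vector ${\bf u}(\theta)$.

Admissibility is a family of Whitehead problems for the groups $V_t$, with points as in Remark~\ref{r:points}. Indeed, \eqref{e:black} has the following meanings.
\begin{itemize}
\item If $x,y\in P$, it says that $\theta$ takes the pair $(a_x,a_y)$, which generates a non-cyclic group, to a conjugate of $(a_{x'},a_{y'})$ by the fiber.
\item If $x\in O$ and $y\in P$, it says $\theta[x,a_yx]=[x',a_{y'}x']$. The case $x\in P$, $y\in O$ is symmetric.
\item If $x,y\in O$, it is already a condition on a link.
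\end{itemize}

Let $(y,x)$ be a white pair in a chain, and put $b=a_{y'}$, choosing the sign so that $a_{x'}=b$. By \eqref{e:white} we have $\theta[y,x]=[y',b^cx']$ for a known short integer $c$. Also $t_{y'}=b^{d}t_{x'}$ for a known short integer $d$. Let $v$ and $u$ be the exponents of $\theta$ at $y$ and $x$ in the adjacent black pairs. Compared with the primed chain, the image under $\theta$ has its tail twisted at this white vertex by $b^{v+c-u}$. The map $f^k$ twists it by $b^{dk}$. By uniqueness of normal forms in $U'$, an admissible $\theta$ satisfies the original condition exactly when
\begin{equation}\label{e:linear}
v+c-u=dk
\end{equation}
at every white pair of the chain.

\subsection{Bounding the exponents}
Suppose that the linked problem has a solution. By Proposition~\ref{p:W}(1) there is a short admissible $\theta_0$, and ${\bf u}(\theta_0)$ is short. Let $\A$ be the product of the groups of the Whitehead problems. The exponents of its elements define a homomorphism $m$ from $\A$ to a free abelian group, and
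\[{\bf u}(\theta\alpha)={\bf u}(\theta)+m(\alpha).\]
So the values of ${\bf u}$ on admissible isomorphisms form the coset ${\bf u}(\theta_0)+\Lambda$, where $\Lambda=m(\A)$.

By Proposition~\ref{p:W}(2), boundedly many short vectors generate a subgroup of finite index in $\Lambda$. Hence $\Lambda$ has bounded rank $\rho$ and a basis of short vectors. Substitute this basis into \eqref{e:linear}, and add the given equations on the shifts. We obtain a solvable integer linear system with short coefficients and $\rho+q$ unknowns. Since the number of unknowns is bounded, it has a short solution. Thus the linked problem has a solution $\theta_1$ whose shifts and exponents are all short.

Some $\rho$ coordinates determine the elements of ${\bf u}(\theta_0)+\Lambda$. Guess these coordinates, the exponents of $\theta_1$ on the black pairs that contain them, and the shifts. For these boundedly many pairs, impose \eqref{e:black} with the guessed exponents as additional conditions on links. The resulting Whitehead problems are solved by $\theta_1$, so Proposition~\ref{p:W}(1) computes a short solution $\theta$ of them. It is admissible and ${\bf u}(\theta)={\bf u}(\theta_1)$. Therefore it satisfies \eqref{e:linear} with the guessed shifts, and solves the linked problem. This completes the proof of Proposition~\ref{p:linear}, and with it the proofs of Theorems~\ref{t:main} and~\ref{t:aut}. \qed

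\end{document}
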